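\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}_f}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ur}{\mathrm{ur}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{conv}[thm]{Convention}

\begin{document}

\title[Towers and Mahler functions]{Towers of difference equations and the algebraic independence of Mahler functions}
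\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $p\in\QQ_+\smallsetminus\{1\}$, call a Hahn series $p$-Mahler of reducible type if it can be reached from $\CC(t)$ by solving finitely many difference equations for $t\mapsto t^p$, each with coefficients in the field already built. Each equation may be an algebraic equation of order one, a linear system of any order, or an analogous system on an abelian variety. We prove that the difference fields generated by such series, in any number of pairwise multiplicatively independent bases, are algebraically independent unless the modular invariant $J$ is algebraic over two of them. More generally, one such field over which $J$ is transcendental is independent from all solutions of algebraic Mahler equations, of all orders, in all independent bases together.
\end{abstract}

\maketitle

\section{Introduction}

Mahler's method~\cite{Mahler} concerns series which satisfy a difference equation for a substitution $t\mapsto t^p$. One expects solutions attached to multiplicatively independent bases to be unrelated. Zannier~\cite{Za} excluded a common transcendental solution of two polynomial equations of order one. Adamczewski and Bell~\cite{AB}, and then Sch\"afke and Singer~\cite{ScSi}, did so for linear equations. Algebraic independence for linear equations with rational coefficients is due to Adamczewski, Dreyfus, Hardouin and Wibmer~\cite{ADHW}, and for several bases over $\QQ^\alg$ to Adamczewski and Faverjon~\cite{AF,AF26}. Our starting point is the theorem of Medvedev, Nguyen and Scanlon~\cite{MNS}. They show that a transcendental solution of $f(t^p)=P(f(t))$, with $P$ a non-exceptional polynomial over $\CC(t)^\alg$, is independent from all solutions of algebraic Mahler equations in a second base.

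We treat a class of equations of unbounded order which contains all of these, and in which solutions may serve as coefficients of further equations. An exception is then unavoidable, since $J(t)=t^{-1}+744+\cdots$ satisfies a modular equation in every base. We prove that $J$ is the only obstruction to independence.

To be precise, let $L=\CC((t^\QQ))$ be the field of Hahn series, with valuation $\ord$. It is algebraically closed and contains the Puiseux series. Let $K=\CC(t)^\alg\subseteq L$. For $r\in\QQ_+$ let $\sigma_r$ be the substitution $t\mapsto t^r$. Each $\sigma_r$ preserves $K$ and $K_J:=K(J)^\alg$.

\begin{Def}\label{def:tower}
Fix $p\in\QQ_+\smallsetminus\{1\}$ and put $\sigma=\sigma_p$. A field $k$ with $K\subseteq k\subseteq L$ is \emph{closed} if it is algebraically closed and $\sigma k=k$. An extension $k\subseteq F$ of closed fields is a \emph{step} if $F=k(x)^\alg$ and one of the following holds.
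\begin{itemize}
\item[(a)] $x\in L$, so that $\sigma x$ is algebraic over $k(x)$.
\item[(b)] $x\in\PP^n(L)$ and $\sigma x=Mx$ with $M\in\GL_{n+1}(k)$.
\item[(c)] $x\in G(L)$ for an abelian variety $G$ over $k$, and $\sigma x=\phi(x)$ for a $k$-isomorphism of varieties $\phi:G\to G^\sigma$.
\end{itemize}
A \emph{$p$-tower} is a field reached from $K$ in finitely many steps. Its elements are \emph{$p$-Mahler of reducible type}. They are of \emph{explicit type} if each step is of kind (b), or of kind (a) with $\sigma x\in k(x)$ or $\sigma^{-1}x\in k(x)$. We write $K\langle f\rangle_p$ for the least closed field containing $f$.
\end{Def}

For example, the power series determined by $f_1(0)=0$, $f_3(0)=1$ and
\[
f_1(t)=t+f_1(t^p)^2,\quad f_2(t)=\prod_{n\geq0}\bigl(1+f_1(t^{p^n})\bigr),\quad f_3(t)=f_3(t^p)+tf_2(t)f_3(t^{p^2})
\]
are of explicit type. The series $J$ and the modular discriminant are of reducible type.

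\begin{thm}\label{thm:main}
Let $p_1,\ldots,p_n\in\QQ_+\smallsetminus\{1\}$ be pairwise multiplicatively independent, and let $f_i$ be $p_i$-Mahler of reducible type. The fields $K\langle f_i\rangle_{p_i}$ are algebraically independent over $K$ if and only if at most one of them contains $J$.

If $f_i$ is of explicit type, then $J\notin K\langle f_i\rangle_{p_i}$. In particular, if every $f_i$ is transcendental and of explicit type, then $f_1,\ldots,f_n$ are algebraically independent over $\CC(t)$.
\end{thm}

Reducibility is needed in only one base. Call a field $A$ \emph{foreign to $p$} if there is a chain $K=A_0\subseteq\cdots\subseteq A_m=A$ with
\[
A_j=A_{j-1}(\sigma_rg_j:r\in\QQ_+)^\alg,
\]
where $g_j\in L$ satisfies a nontrivial algebraic $\sigma_{q_j}$-difference equation over $A_{j-1}$, of any order, and $p,q_j$ are multiplicatively independent. The $q_j$ may differ from one another.

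\begin{thm}\label{thm:general}
Let $T$ be a closed subfield of a $p$-tower. Then $T$ is algebraically independent over $K$ from every field foreign to $p$ if and only if $J\notin T$.
\end{thm}

We do not know whether this holds for every closed field of finite transcendence degree. Nor do we describe all the relations between two towers which both contain $J$.

The proof in~\cite{MNS} rests on Ritt's theory of polynomial decompositions, which is not available for steps of kind (a). We use instead a theorem on skew-commuting correspondences. Let $k\subseteq F$ be algebraically closed fields of characteristic zero with $F$ of transcendence degree one over $k$. A \emph{curve field} is a finitely generated extension $E\neq k$ of $k$ inside $F$. An automorphism of $F$ preserving $k$ is \emph{bounded} if it preserves some curve field. For a smooth curve $Y$ with $k(Y)\subseteq F$, let $k(Y)^\ur\subseteq F$ be the union of the function fields of its finite \'etale covers.

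\begin{thm}\label{thm:curves}
Suppose that $k\cong\CC$ as a field, that $\Gamma\cong\ZZ^2$ acts on $F$ preserving $k$, and that no $\gamma\neq1$ in $\Gamma$ is bounded. Then $\Gamma$ preserves $k(Y)^\ur$ for a curve $Y$ which is $\Gm$, an elliptic curve, or a quotient of the upper half plane by a torsion-free arithmetic lattice.
\end{thm}

Nie and Zhao~\cite{NZ} prove the corresponding classification for two twisted rational maps. In that case arithmetic quotients do not occur.

Section~\ref{sec:curves} proves Theorem~\ref{thm:curves} with Willis's scale function, whose relevance to difference fields was pointed out by Chatzidakis and Hrushovski~\cite{CH12}. Section~\ref{sec:linear} treats steps of kinds (b) and (c) over $K$. We cannot quote~\cite{ScSi,ADHW} there, because we need algebraic coefficients, rational bases and Hahn series, but the reduction to pairs of compatible systems follows their plan. Both sections compare limits along different directions of $\ZZ^2$, an idea from the rigidity theory of higher rank actions~\cite{KS,Schmidt}. Section~\ref{sec:towers} moves a dependence at any level of a tower down to $K$ and proves Theorems~\ref{thm:main} and~\ref{thm:general}. That descent, like Proposition~\ref{prop:group}, is modelled on the analysis of types in~\cite{CH99}, although we use no model theory.

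\section{Skew-commuting correspondences}\label{sec:curves}

\begin{conv}
In this section $k\subseteq F$ is as above, and a finitely generated abelian group $\Gamma$ acts on $F$ preserving $k$. Places are trivial on $k$. For a curve field $E$ and nonempty $D\subseteq\Gamma$, let $E_D$ be the compositum of the fields $\delta E$ with $\delta\in D$. Put $U_D=\Gal(F/E_D)$ and $U=\Gal(F/E)$. Once $\gamma$ is fixed, the subscripts $[i,j]$ and $\pm$ stand for $\{\gamma^i,\ldots,\gamma^j\}$ and $\gamma^{\pm\NN}$, where $0\in\NN$. For a place $v$ of $F$, let $I_v\subseteq U$ be its inertia group.
\end{conv}

\subsection{Minimizing fields}

Let $s(\gamma)$ be the least value of $[E\cdot\gamma E:E]$ as $E$ ranges over curve fields. Call $E$ \emph{minimizing} for $\gamma$ if it attains this value. The group $\operatorname{Aut}(F/k)$ is totally disconnected and locally compact, and its compact open subgroups are the groups $\Gal(F/E)$~\cite[\S6.3]{Shimura}. So Willis's theorems read as follows.

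\begin{fact}[{\cite{Wi94,Wi01} and \cite[Theorem 5.5 and \S6]{Wi04}}]\label{fact:willis}
A field minimizing for $\gamma$ is minimizing for every integer power of $\gamma$, and the compositum of two such fields is minimizing for $\gamma$. Some curve field is minimizing for all elements of $\Gamma$. There are finitely many nonzero homomorphisms $\rho_i:\Gamma\to\ZZ$ and integers $s_i\geq2$ with
\[
s(\gamma)=\prod_i s_i^{\max(\rho_i(\gamma),0)}.
\]
\end{fact}

In particular, $\gamma$ is bounded exactly when $s(\gamma)=s(\gamma^{-1})=1$.

\begin{lem}\label{lem:min}
Let $E$ be minimizing for $\gamma$.
\begin{enumerate}
\item $E_+$ and $E_-$ are linearly disjoint over $E$. Hence $U=U_+U_-$.
\item If $E'\supseteq E$ is minimizing, then $E'_{\langle\gamma\rangle}$ is finite over $E_{\langle\gamma\rangle}$.
\item $s(\gamma)=\lim_n[E'\cdot\gamma^nE':E']^{1/n}$ for every curve field $E'$. Hence $s$, and the property of being minimizing, are unchanged by an extension of the base difference field $k$ which is linearly disjoint from $F$.
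\end{enumerate}
\end{lem}

\begin{proof}
Each $E_{[i,j]}$ is minimizing, so $[E_{[i,j+1]}:E_{[i,j]}]=s(\gamma)$. This gives (1). It also gives $[E'_{[i,j]}:E_{[i,j]}]=[E':E]$, and so (2). The formula in (3) holds for $E$, and changing the curve field alters the degrees by factors bounded independently of $n$.
\end{proof}

\subsection{The graph of a correspondence}

Fix an unbounded $\gamma$ and a field $E$ minimizing for it. Form a directed graph whose vertices are the places of $E$. Each place $z$ of $E\cdot\gamma E$ is an edge from $z|_E$ to $\gamma^{-1}(z|_{\gamma E})$. Let $S$ be the finite set of endpoints of edges ramified over $E$ or over $\gamma E$. Vertices outside $S$ have out-degree $a=s(\gamma)$ and in-degree $b=s(\gamma^{-1})$.

Call a vertex \emph{trapped} if it lies in $S$, or if it has finitely many descendants and finitely many ancestors in the graph with $S$ deleted. By K\"onig's lemma, an untrapped vertex begins an infinite forward or backward path which avoids $S$ and repeats no vertex. By Lemma~\ref{lem:min}(1), the edges of this path extend to a place of $E_+$, or of $E_-$, unramified over $E$.

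The next proof ends with a skew version of the bounds on finite \'etale orbits due to Krishnamoorthy~\cite{Kr} and Bella\"iche~\cite{Be}.

\begin{lem}\label{lem:trapped}
If $k\cong\CC$, then only finitely many vertices are trapped.
\end{lem}

\begin{proof}
Delete $S$, and let $S'$ be the finite set of vertices which lose an edge. Suppose $a>b$. A finite set $\Sigma$ closed under taking descendants satisfies $a(|\Sigma|-|S'|)\leq b|\Sigma|$. So the union of all such sets is finite. The case $a<b$ is symmetric.

Suppose $a=b$. At each vertex, pair incoming with outgoing edges as far as possible. This partitions the edges into trails. Trails can end only in $S'$, so finitely many of them have an end. Let $\Sigma$ be the strongly connected component of a trapped vertex. It is finite, and every trail meeting it is finite. With finitely many exceptions, $\Sigma$ avoids $S'$ and meets only closed trails. Then $\Sigma$ is a connected component of the original graph, disjoint from $S$.

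Assume there are three such components $\Sigma_0,\Sigma_1,\Sigma_2$, and identify $k$ with $\CC$. For $i=1,2$ and $j\in\ZZ$, the Riemann surface of $\gamma^jE$ carries a unique differential $\omega_{i,j}$ with simple poles, purely imaginary periods and residue divisor $\gamma^j(|\Sigma_0|\Sigma_i-|\Sigma_i|\Sigma_0)$. The divisors for $j$ and $j+1$ have the same pullback to $E_{[j,j+1]}$. By uniqueness, $\omega_{i,j}=\omega_{i,j+1}$ in $\Omega_{F/k}$. Hence the nonconstant function $\omega_{1,0}/\omega_{2,0}$ lies in $\bigcap_j\gamma^jE$, and $\gamma$ is bounded. This is a contradiction.
\end{proof}

\begin{lem}\label{lem:key}
Let $M'$ be a finite $\gamma$-stable extension of $M=E_{\langle\gamma\rangle}$. If $v|_E$ is not trapped and $I_v$ fixes $M$, then $I_v$ fixes $M'$.
\end{lem}

\begin{proof}
We may take $M'/M$ Galois. Replacing $\gamma$ by $\gamma^{-1}$ if necessary, we may take the infinite path from $v|_E$ to run forward. If $M'$ is the splitting field of $Q$ over $M$, then it is also the splitting field of each $Q^{\gamma^j}$. So we may assume that $Q$ has coefficients in some $E_{[-m,0]}$. Let $E'$ be its splitting field over $E_{[-m,0]}$. Then $M'=M\cdot\gamma^jE'$ for all $j$.

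Since $U=U_+U_-$, there is $u\in U_-$ such that $w=uv$ restricts on $E_+$ to the place given by the path. The group $I_w=uI_vu^{-1}$ fixes $E_-$ and $E_+$. Suppose that $I_v$ moves $M'$. Then it moves $E'$, and so does $I_w$ because $uE'=E'$. Hence $I_w$ moves every $\gamma^jE'$ while fixing $\gamma^jE$. So each of the infinitely many vertices of the path is a branch point of $E'/E$, which is impossible.
\end{proof}

\subsection{Invariant curves with parameters}

Let $\sigma$ be unbounded on $F$. A \emph{group point} of $F$ is a point $P\in G(F)$, where $G$ is $\Gm$ or an elliptic curve over $k$, such that $k(P)=k(G)$ is minimizing for $\sigma$ and every minimizing field lies in $k(G)^\ur$. Two points $P\in G$ and $P'\in G'$ are \emph{affinely related} over $k$ if $nP'-\psi(P)\in G'(k)$ for some $n\geq1$ and some isogeny $\psi$.

Any two group points of $F$ are affinely related. Indeed, if one group is $\Gm$, then all minimizing fields have genus zero, so the other is $\Gm$ too. As the fields $E_{[-n,n]}$ have unbounded degree, $P'$ then has roots of unbounded order in $k(P^\QQ)$, and so it is a monomial in $P$. If both groups are elliptic, then $k(P,P')$ has genus one, so the locus of $(P,P')$ is a coset. In particular, $\sigma P$ is affinely related to $P$.

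\begin{prop}\label{prop:group}
Inside a difference field, let $k_i\subseteq k$ and $k_i\subseteq F_i\not\subseteq k$, for $i=1,2$, be algebraically closed $\sigma$-stable subfields. Assume that $F_i/k_i$ has transcendence degree one and that $\sigma$ is unbounded on it. Suppose that $(kF_1)^\alg=(kF_2)^\alg$, but that $F_1$ and $F_2$ are independent over $k_1k_2$. Then each $F_i$ has a group point, and these points are affinely related over $k$.
\end{prop}

\begin{proof}
Take any minimizing fields $E_i\subseteq F_i$. Over $k$, the fields $kE_i$ and $E=kE_1E_2$ are minimizing. Let $x$ be a place of $kE_1$ which is not $k_1$-rational. It is unramified in $kF_1$. Since it is generic over $k_1$, the forward and backward paths of length $n$ from $x$ avoid $S$ and have $s(\sigma^{\pm1})^n$ distinct endpoints. So $x$ is not trapped, and Lemmas~\ref{lem:min}(2) and~\ref{lem:key} show that $x$ is unramified in $E$.

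In characteristic zero, a cover whose branch points are $k_1$-rational is defined over $k_1$. By symmetry, $E=kE_1'=kE_2'$ for minimizing fields $E_i'$ with $E_i\subseteq E_i'\subseteq F_i$. Call such a pair $(E_1',E_2')$ matched. We have shown that matched pairs are cofinal among pairs of minimizing fields.

A matched pair gives an isomorphism of curves over $k$ which is not defined over $(k_1k_2)^\alg$. So the genus is at most one. If some matched pair has genus one, then all larger pairs are unramified over it, and we are done. Otherwise fix a matched pair. Its M\"obius transformation carries the branch points of larger pairs on one side to those on the other. These points are rational over $k_1$ and $k_2$ respectively, so there are at most two on each side. There are exactly two because $\sigma$ is unbounded. Placing them at $0$ and $\infty$ gives the required points on $\Gm$.
\end{proof}

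\subsection{Completing the proof of Theorem~\ref{thm:curves}}

Assume the hypotheses of the theorem, and fix $E$ minimizing for all of $\Gamma$. The $\rho_i$ are not all proportional. Their kernels $\langle\beta_1\rangle,\ldots,\langle\beta_m\rangle$ therefore cut the plane into closed sectors $\pm C_1,\ldots,\pm C_m$ with $m\geq2$. Choose $\gamma_i$ interior to $C_i$.

If $\gamma$ is interior to a sector $C$, then $E_{\gamma^\NN}=E_C$. Indeed, given $\alpha\in C$, write $\gamma^n=\alpha\beta$ with $\beta\in C$. Then
\[
[E_{\{1,\alpha,\gamma^n\}}:E]\leq s(\alpha)s(\beta)=s(\gamma^n)=[E_{\{1,\gamma^n\}}:E].
\]
We also need the following remark.
\begin{itemize}
\item[$(*)$] For every choice of signs, $\bigcup_i\pm C_i$ contains some $\langle\beta_j\rangle$.
\end{itemize}
This holds because the union and its negative are closed sets covering the connected punctured plane, so they share a boundary ray.

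\begin{lem}\label{lem:branch}
The extension $E_\Gamma/E$ has finitely many branch points.
\end{lem}

\begin{proof}
We have $U_D=U_{D\gamma^\NN}U_{D\gamma^{-\NN}}$ for finite $D$ by Lemma~\ref{lem:min}(1), and for all $D$ by compactness. Apply this for $\gamma_1,\ldots,\gamma_m$ in turn. By $(*)$, each resulting factor of $U$ lies in some $U_{\langle\beta_j\rangle}$. So these groups generate $U$.

Let $x$ be a place of $E$ which is trapped for none of the $\gamma_i$ or $\beta_j$. This excludes finitely many places. Let $\Sigma$ be the set of $v$ above $x$ with $I_v\subseteq U_\Gamma$. By Lemmas~\ref{lem:min}(2) and~\ref{lem:key}, for each $j$ it is also the set of $v$ above $x$ with $I_v\subseteq U_{\langle\beta_j\rangle}$. Hence $\Sigma$ is stable under every $U_{\langle\beta_j\rangle}$, and so under $U$. Since $U$ is transitive on the places above $x$, it remains to show that $\Sigma\neq\varnothing$.

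For each $i$, the place $x$ has an unramified extension to $E_{C_i}$ or to $E_{-C_i}$. By $(*)$, for some $j$ it has unramified extensions to both $E_{\beta_j^\NN}$ and $E_{\beta_j^{-\NN}}$. These fields are linearly disjoint over $E$, so the two places have a common extension $v$. Then $v\in\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:curves}]
Choose a sector $C$ on whose interior one $\rho_i$ is positive and another is negative. Let $\gamma$ be interior to $C$. Then $a=s(\gamma)$ and $b=s(\gamma^{-1})$ are at least $2$. Let $g_n$ be the genus of $E_{[0,n]}$, and let $e_{m,n}(v)$ be the ramification index of $v$ in $E_{[-m,n]}/E$. Let $\mu_x$ be the $U$-invariant probability measure on the places above $x$. The Riemann--Hurwitz formula reads
\[
\chi(m,n):=\frac{2g_{m+n}-2}{b^ma^n}=2g_0-2+\sum_x\int\Bigl(1-\frac1{e_{m,n}}\Bigr)\,d\mu_x.
\]
So $\chi$ is nondecreasing in each variable, and it is bounded by Lemma~\ref{lem:branch}.

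The sequences $\chi(n,0)$, $\chi(0,n)$ and $\chi(n,n)$ have the same limit. This is clear if $a=b$. If $a\neq b$, the identity $\chi(n,0)=(a/b)^n\chi(0,n)$ forces $g_n\leq1$ for all $n$, and all three limits vanish.

It follows that the limits of $1/e_{n,0}$, $1/e_{0,n}$ and $1/e_{n,n}$ agree $\mu_x$-almost everywhere. The first two are independent random variables by Lemma~\ref{lem:min}(1). So all three are almost everywhere a constant $1/\nu(x)$, with $\nu(x)\in\ZZ_{>0}\cup\{\infty\}$. Thus almost every place above $x$ has ramification index $\nu(x)$ in $E_{\langle\gamma\rangle}/E$. The function $\nu$ is determined by $E_+=E_C$, so it does not depend on $\gamma$.

Let $z$ be an edge from $x$ to $y$. On the places above $z$, the measures invariant under $U$ and under $\gamma U\gamma^{-1}$ are proportional. Computing the ramification index in $E_{\langle\gamma\rangle}/E_{[0,1]}$ of a typical such place gives
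\[
\frac{\nu(x)}{e(z/E)}=\frac{\nu(y)}{e(z/\gamma E)}\in\ZZ_{>0}\cup\{\infty\}.
\]
So the correspondence is \'etale on both sides for the orbifold structure $\nu$. Hence $\gamma$ preserves the maximal extension $\widetilde E$ of $E$ whose ramification indices divide $\nu$. The interior points of $C$ generate $\Gamma$, so $\Gamma$ preserves $\widetilde E$.

As $\widetilde E/E$ is infinite, the orbifold is Euclidean or hyperbolic, and it has a finite cover $Y$ without orbifold points. Then $\widetilde E=k(Y)^\ur$, and $Y$ is $\Gm$, an elliptic curve, or the quotient of the upper half plane by a lattice $\Lambda$. In the last case the fields $\delta(k(Y))$ correspond to lattices commensurable with $\Lambda$. If $\Lambda$ were not arithmetic, its commensurator would be a lattice by Margulis's theorem~\cite{Margulis}; compare~\cite{Mo}. Then $\bigcap_\delta\delta(k(Y))$ would be a $\Gamma$-stable curve field, contrary to hypothesis.
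\end{proof}

\section{Independence for linear and abelian type}\label{sec:linear}

\begin{conv}
From now on $\sigma=\sigma_p$, and $\Gamma$ denotes a subgroup of $\QQ_+$ of rank two. Eigenvectors are nonzero and have eigenvalues in $\CC$. We put $V=\Omega_{L/K}$, on which $\QQ_+$ acts semilinearly.
\end{conv}

\subsection{Eigenvectors}

For integer $p$, the first assertion below is a theorem of Roques~\cite{Roques}.

\begin{lem}\label{lem:hahn}
A finite-dimensional $L$-space with a $\sigma$-semilinear bijection has a basis whose $\CC$-span $W$ is $\sigma$-stable. Every finite-dimensional $\sigma$-stable $\CC$-subspace lies in $W$. Consequently, stable $L$-subspaces are spanned by vectors of $W$, and $L$-dependent eigenvectors are $\CC$-dependent.
\end{lem}

\begin{proof}
We may assume $p>1$. Let $v(m)$ be the least order of a coordinate of $m$ in some basis. The functions $p^{-n}v(\sigma^nm)$ converge uniformly to an additive norm $\hat v$ with $\hat v(\sigma m)=p\hat v(m)$. Since $L$ is spherically complete, $\hat v$ has an orthogonal basis. Its values form finitely many cosets of $\QQ$, permuted by multiplication by $p$, so they are rational. Hence there is an orthonormal basis $e$, and $\sigma e=Me$ with $M$ invertible over the valuation ring. If $M_0$ is the constant term of $M$, then $M_0^{-n}\sigma^ne$ converges to a basis $e'$ with $\sigma e'=M_0e'$.

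The coordinates in $e'$ of a finite-dimensional stable $\CC$-subspace span a finite-dimensional stable $\CC$-subspace of $L$. After constant terms are removed, its nonzero elements have finitely many orders, and these are permuted by multiplication by $p$. So the coordinates are constant.
\end{proof}

\begin{lem}\label{lem:eigen}
Let $A$ be foreign to $p$, and let $\eta\in L\,dA\subseteq V$ be a $\sigma$-eigenvector. Then the $\CC$-span of the $\sigma_r\eta$, for $r\in\QQ_+$, contains a $\Gamma$-eigenvector for some $\Gamma\ni p$.
\end{lem}

\begin{proof}
Call this span $W$. Its nonzero elements are $\sigma$-eigenvectors. Put $V_j=L\,dA_j$. Take $j$ least with $W\cap V_j\neq0$, and take $\xi\neq0$ in this intersection. The equation for $g_j$ shows that the $\sigma_{q_j}^n\xi$ span a finite-dimensional $L$-subspace of $V/V_{j-1}$. By Lemma~\ref{lem:hahn}, some nonzero $Q\in\CC[X]$ has $Q(\sigma_{q_j})\xi\in W\cap V_{j-1}=0$. So $\sigma_{q_j}$ has an eigenvector in $W$.
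\end{proof}

\subsection{Commutative groups}

Let $K_0=\CC(t^a:a\in\QQ)$ and $\cS=\operatorname{Hom}(\QQ,\CC^\times)$. Each $c\in\cS$ embeds $K_0$ in $\CC((z))$ by $t^a\mapsto c(a)e^{az}$, and so defines a valuation $v_c$. Those $c$ for which $c(1)$ is a root of unity form a copy of the finite adeles $\Af$. Those with $c(1)=1$ form $\widehat\ZZ=\Gal(K_0/\CC(t))$. The remaining $c$ are injective.

Call $c$ \emph{generic} if it is injective or is an adele with no zero component. Generic points have full measure in each coset of $\widehat\ZZ$, and they have the following property.
\begin{itemize}
\item[$(\dagger)$] For $n\geq1$ and finite $\Sigma\subseteq\CC^\times$, the $r\in\Gamma$ with $c(r/n)\in\Sigma$ have bounded denominators. In particular, they are bounded away from $0$.
\end{itemize}
A finite extension $K'\neq K_0$ of $K_0$ comes from some $\CC(t^{1/n})$ and is not unramified over $\Gm$. So it ramifies at $v_c$ exactly when $c(1/n)$ lies in a certain finite nonempty set. By $(\dagger)$, no $\sigma_r$ with $r\neq1$ preserves $K'$.

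Let $G$ be $\Ga$, $\Gm$ or an abelian variety over $\CC$. Let $V_G\subseteq V$ be the $\CC$-span of the forms $P^*\omega$, where $P\in G(L)$ and $\omega$ is an invariant form over $\CC$.

\begin{prop}\label{prop:comm}
There is no $\Gamma$-eigenvector in $V_G$, or in $V_{\Ga}+V_{\Gm}$.
\end{prop}

\begin{proof}
We use a standard remark; compare~\cite{Ax}. An invariant form which vanishes on an irreducible subvariety $Z$ of a commutative group vanishes on the subgroup generated by $Z-Z$, since that subgroup is dominated by a power of $Z$ through a signed sum.

Hence the sum $V_{\Ga}+V_{\Gm}$ is direct. Also $V_{\Ga}=L/K$. For the other $G$, the remark identifies $V_G$ with the tensor product, over the semisimple algebra $\QQ\otimes\End G$, of the space of invariant forms and $G(L)/G(K)$. So $V_G$ is a direct summand of a sum of copies of $\CC\otimes G(L)/G(K)$.

Put $G^0=G(\CC)$, except that $G^0=\CC^\times t^\QQ$ for $\Gm$. For a field $k$ write $N(k)=\CC\otimes G(k)/G^0$, omitting the tensor product for $\Ga$. We must show that $N(L)/N(K)$ has no $\Gamma$-eigenvector.

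We claim that $N(K)$ is a free $\CC[\QQ_+]$-module. Decompose it into isotypic components under $\Gal(K/K_0)$. The nontrivial components are permuted freely, because no $\sigma_r\neq1$ preserves a proper finite extension of $K_0$. The trivial component is $N(K_0)$, which is zero for an abelian variety. Let $\mathcal F$ be the space of functions $c\mapsto\varphi(c(1/n))$ on $\cS$, with $n\geq1$ and $\varphi$ finitely supported. For $\Gm$, divisors identify $N(K_0)$ with $\mathcal F$. For $\Ga$, the submodule $\bigoplus_{a\neq0}\CC t^a$ is free, and polar parts identify the quotient with a sum of twists of $\mathcal F$ by characters. So it suffices to show that $\mathcal F$ is free.

The nonzero cosets of $\Af$ in $\cS$ are permuted freely. There remains $C_c^\infty(\Af)$, which we decompose under the characters $\chi=\prod\chi_\ell$ of $\widehat\ZZ^\times$. The $\chi_\ell$-part of $C_c^\infty(\QQ_\ell)$ is free of rank one over $\CC[\ell^\ZZ]$. A generator is $1_{\ZZ_\ell}$ if $\chi_\ell$ is trivial, and $\chi_\ell1_{\ZZ_\ell^\times}$ otherwise. Taking restricted tensor products proves the claim.

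Now let $p,q$ be generators of $\Gamma$. Suppose that $P\in N(L)$, and that $a=(\sigma_p-\lambda)P$ and $b=(\sigma_q-\mu)P$ lie in $N(K)$. Then $(\sigma_q-\mu)a=(\sigma_p-\lambda)b$. By freeness, $a=(\sigma_p-\lambda)c$ with $c\in N(K)$. The formal logarithm identifies $N(L)$ with a space of series without constant term. Comparing orders shows that $\sigma_p-\lambda$ is injective there. Hence $P=c$.
\end{proof}

\subsection{Compatible linear systems}

A \emph{$\Gamma$-module} is a finite-dimensional vector space with a semilinear action of $\Gamma$.

\begin{lem}\label{lem:bundle}
Every nonzero $\Gamma$-module $\cM$ over $K_0$ has a $\Gamma$-eigenvector.
\end{lem}

\begin{proof}
Fix a basis $e$. Let $v$ be either $v_c$ with $c$ generic, or one of the valuations $v_0$, $v_\infty$ with $v_0(t)=1=-v_\infty(t)$. For $r\in\Gamma$, let $v^r$ be the additive norm for which $\sigma_re$ is orthonormal. Fix $\gamma\in\Gamma$. As $r\to0$ we have $v^{r\gamma}-v^r=O(r)$ uniformly, and for $v_c$ this difference is eventually zero by $(\dagger)$. So, if $\gamma<1$, the norms $v^{\gamma^n}$ converge to a norm $\hat v$. Passing through $\gamma^n\gamma'^n$ shows that every $\gamma'<1$ gives the same limit. Moreover $\hat v(\sigma_rm)=\widehat{v\circ\sigma_r}(m)$.

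\emph{Step 1: invariance under $\widehat\ZZ$.} Write $\widehat\ZZ$ as the product of the $\ZZ_\ell$, for the finitely many primes occurring in $\Gamma$, and one remaining factor. Since $\Gamma$ has rank two, for each factor there is $\gamma<1$ in $\Gamma$ which is a unit in that factor. Replace $t$ by a root of $t$ so that, for these $\gamma$, the basis $\sigma_\gamma e$ lies in $\cM_1=\CC(t)e$. Let $\widehat\ZZ$ act on coordinates in $e$. Each factor fixes the bases $\sigma_\gamma^ne$ for its own $\gamma$. Changing one factor at a time, we obtain $\hat v(um)=\widehat{v\circ u}(m)$ whenever $u\in\widehat\ZZ$ and both $v$ and $v\circ u$ are among our valuations.

\emph{Step 2: lattices on $\Gm$.} The field $\CC(t)$ is $v_c$-dense in $K_0$, so $\hat v_c$ has an orthonormal basis in $\cM_1$. By Step 1, one basis serves for all generic $c$ with a given value $x=c(1)$.

For all but finitely many $x$, the basis $e$ serves. Indeed, write one of our $\gamma$ as $a/b$ in lowest terms, and let $\Sigma$ be the set of poles in $\Gm$ of its matrix and the inverse matrix. For random $c$ with $c(1)=x$, the event $c(\gamma^n)\in\Sigma$ has probability at most $|\Sigma|b^{-n}$. For each $n$, it is impossible for all but finitely many $x$. So for almost all $x$, some generic $c$ avoids all these events, and then $\hat v_c=v_c^1$.

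\emph{Step 3: lattices at $0$ and $\infty$.} By Step 1 and averaging, the decomposition $\cM=\bigoplus_{a\in\QQ/\ZZ}t^a\cM_1$ is orthogonal for $\hat v_0$. On $\cM_1$, this norm is at bounded distance from $v_0^1$ and the valuation is discrete, so there is an orthogonal basis. It is then an orthogonal basis of $\cM$. The values of $\hat v_0$ are rational, as in Lemma~\ref{lem:hahn}. After passing to a further root of $t$, we have an orthonormal basis in $\cM_1$. The same holds at $\infty$.

These lattices define a vector bundle on $\PP^1$. By the Birkhoff--Grothendieck theorem, there is a basis $(m_i)$ which is orthonormal for $\hat v_0$ and all $\hat v_c$, and orthogonal for $\hat v_\infty$. Put $d_i=\hat v_\infty(m_i)$. The vectors integral at all $\hat v_c$ form the $\Gamma$-stable set $\bigoplus\CC[t^\QQ]m_i$. On its nonzero elements, $\hat v_0+\hat v_\infty$ has maximum $\max d_i$, and $\sigma_r$ multiplies this function by $r$. So $\max d_i=0$. The vectors integral everywhere thus form the nonzero $\Gamma$-stable space $\bigoplus_{d_i=0}\CC m_i$, which contains an eigenvector.
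\end{proof}

\begin{lem}\label{lem:end}
Let $\cM$ be a $\Gamma$-module over $K$ of dimension at least two. The space $\cN$ of its endomorphisms of trace zero has a $\Gamma$-eigenvector.
\end{lem}

\begin{proof}
Let $H$ be the set of $h\in\Gal(K/K_0)$ with the following property: for each finite Galois $K'/K_0$, the $r\in\Gamma$ for which $h$ moves $\sigma_rK'$ have bounded denominators. This is a normal subgroup, normalized by $\Gamma$. By $(\dagger)$ it contains the inertia groups at generic points, so it is dense.

Choose primes $\ell,\ell'$ whose valuations are independent on $\Gamma$. Choose $\beta,\gamma\in\Gamma$ such that both valuations of $\beta$ are negative and $\ord_\ell\gamma<0<\ord_{\ell'}\gamma$. Fix a basis $e$, and a finite Galois $K'/K_0$ containing the entries of the matrices of $\sigma_\beta$ and $\sigma_\gamma$. The degrees $[K'_{[0,n+1]}:K'_{[0,n]}]$, formed with $\sigma_\gamma$, are nonincreasing. Replacing $K'$ by some $K'_{[0,n]}$, we may assume that they are constant. Then $K'_+$ and $K'_-$ are linearly disjoint over $K'$.

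For $g\in\Gal(K/K_0)$, let $g^{(r)}$ be the $g$-semilinear map of $\cM$ fixing $\sigma_re$. If $g$ fixes $\sigma_rK'$, then $g^{(r)}=g^{(r\beta)}=g^{(r\gamma)}$. Let $H'\supseteq H$ be the group of those $g$ which fix $\sigma_\gamma^nK'$ for all large $|n|$. It has two actions on $\cM$, given by $g_\pm=g^{(\gamma^{\pm n})}$ for large $n$.

The two actions agree on $H$. To see this, take $j\gg n\gg0$ and follow the lattice path with corners $\gamma^n$, $\gamma^n\beta^j$, $\gamma^{-n}\beta^j$, $\gamma^{-n}$. All its points have large denominators. Also, for $h\in H$ and $r\in\Gamma$ we have $h^{(\gamma^nr)}=h^{(\gamma^n)}$ for large $n$. Hence $\Gamma$ normalizes the action of $H$. As $K^H=K_0$, the space $\cN^H$ is a $\Gamma$-module over $K_0$ of dimension at most $\dim\cN$. By Lemma~\ref{lem:bundle}, it suffices to show that $\cN^H\neq0$.

Suppose that $\cN^H=0$. For $g\in H'$, the linear map $g_-^{-1}g_+$ commutes with $H$, because $H$ is normal. So it is scalar, and $g_+=g_-$ on $\cN$. Let $h\in H$ fix $K'$. Write $h=g'g''$, where $g'$ fixes $K'_+$ and $g''$ fixes $K'_-$. Both factors lie in $H'$, since $h$ does. On $\cN$ we get
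\[
h_+=g'_+g''_-=(g')^{(1)}(g'')^{(1)}=h^{(1)}.
\]
So the invariants of $H\cap\Gal(K/K')$ are a $K'$-form of $\cN$. The group $H$ acts semilinearly on this form through $\Gal(K'/K_0)$. Galois descent gives $\cN^H\neq0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:cobham}
A finite-dimensional $\Gamma$-stable $K$-subspace of $L$ lies in $K$.
\end{prop}

\begin{proof}
Otherwise choose a stable space $\cM\supsetneq K$ of least dimension, allowing passage to subgroups of finite index in $\Gamma$. Then $\cM/K$ is irreducible for every such subgroup.

Suppose that $\dim\cM/K\geq2$, and let $\varphi$ be the endomorphism given by Lemma~\ref{lem:end}. Its kernel is stable, so it is invertible. Its determinant is an eigenvector in $K$, hence constant. So a subgroup of finite index commutes with $\varphi$. Then $\varphi$ has constant characteristic polynomial and stable eigenspaces, so it is scalar. This is impossible because its trace is zero.

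Thus $\cM=K+Ky$ and $\sigma_ry\in a_ry+K$ for a cocycle $(a_r)$ in $K^\times$. Fix $p\neq1$ in $\Gamma$. By Lemma~\ref{lem:hahn} there is $u\in L^\times$ such that $b_r=a_ru/\sigma_ru$ is constant for $r=p$. The cocycle identity gives $\sigma_pb_r=b_r$, so every $b_r$ is constant. Now $du/u$ is fixed by $\Gamma$, so $u\in K$ by Proposition~\ref{prop:comm}. Then $d(y/u)$ is a $\Gamma$-eigenvector, contradicting the same proposition.
\end{proof}

\begin{lem}\label{lem:constant}
In a step of kind \textup{(c)}, we may take $G$ to be defined over $\CC$. Then $\sigma x=\psi x+a$ with $\psi\in\operatorname{Aut}G$ and $a\in G(k)$.
\end{lem}

\begin{proof}
We have $G\cong G^\sigma$, and $G$ has finitely many polarizations of a given degree up to automorphism~\cite{NN}. So the moduli point of $G$, with any polarization, is fixed by a power of $\sigma$. It is therefore constant.
\end{proof}

\begin{prop}\label{prop:linear}
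A field $A$ foreign to $p$ contains no nontrivial step over $K$ of kind \textup{(b)} or \textup{(c)}.
\end{prop}

\begin{proof}
For kind (c), the forms $x^*\omega$ span a nonzero finite-dimensional $\sigma$-stable $\CC$-subspace of $V_G\cap L\,dA$. This contradicts Lemma~\ref{lem:eigen} and Proposition~\ref{prop:comm}.

For kind (b), consider all $Y\in\GL_n(L)$, for all $n$, which satisfy an equation $\sigma Y=MYC^{-1}$ with $M\in\GL_n(K)$ and $C\in\GL_n(\CC)$. Let $Z$ be the locus of $Y$ over $K$, and put $G=Y^{-1}Z$. Then $G^\sigma=CGC^{-1}$. Applying Lemma~\ref{lem:hahn} to the ideal of $G$ in each degree, we see that $G$ is defined over $\CC$. Specializing $Y$ gives $Z=yG$ for all $y\in Z$. So $G$ is a connected group, and after left multiplication by a matrix over $K$, the point $Y$ is generic in $G$.

Let $W_Y$ be the $\CC$-span of the entries of $Y^{-1}dY$, and let $N_Y$ be the $K$-span of the entries of $dY\,Y^{-1}$. The space $W_Y$ is $\sigma$-stable, and
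\[
L\otimes_\CC W_Y=L\otimes_KN_Y=L\,dK(Y)\subseteq V.
\]
The class of matrices $Y$ is closed under block sums and under each $\sigma_r$. So the unions $W=\bigcup W_Y$ and $N=\bigcup N_Y$ are $\QQ_+$-stable vector spaces.

Let $x\in\PP^n(A)$ define a nontrivial step. By Lemma~\ref{lem:hahn}, its homogeneous coordinates may be taken to be $Yc$ for some such $Y$ and a constant vector $c$. So $LW_Y\cap L\,dA$ is nonzero and $\sigma$-stable, and it contains a $\sigma$-eigenvector of $W_Y$. By Lemma~\ref{lem:eigen}, $W$ contains a $\Gamma$-eigenvector $\eta$.

Enlarging $Y$, write $\eta=\lambda(Y^{-1}dY)$ with $\lambda\in(\operatorname{Lie}G)^*$. The least $K$-subspace $\cM\subseteq L$ with $\eta\in\cM\otimes_KN$ is $\Gamma$-stable. It is spanned by the coordinates of $\lambda\circ\operatorname{Ad}(Y^{-1})$. By Proposition~\ref{prop:cobham}, these coordinates lie in $K$. Since $Y$ is generic, $\lambda$ is invariant under $G$. It therefore factors through the Lie algebra of $G/[G,G]$, a product of copies of $\Ga$ and $\Gm$. Hence $\eta\in V_{\Ga}+V_{\Gm}$, contradicting Proposition~\ref{prop:comm}.
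\end{proof}

\section{Independence for reducible type}\label{sec:towers}

A step of kind (a) on which $\sigma$ is bounded is also of kind (b) or (c). Indeed, a stable curve field gives a point on $\PP^1$ or on a Jacobian. We first finish the study of steps over $K$, and then reduce everything to them.

\begin{lem}\label{lem:modular}
Let $y\in L\smallsetminus\CC$ satisfy $\Phi_N(y,\sigma y)=0$ for a modular polynomial $\Phi_N$. Then $y=J(\zeta t^s)$ with $\zeta$ a root of unity and $s\in\QQ_+$. In particular, $K(y)^\alg=K_J$.
\end{lem}

\begin{proof}
Each $\sigma^ny$, for $n\in\ZZ$, satisfies a modular equation with $y$. Over finite values of $y$, modular equations have ramification indices at most three. So if $\ord y\geq0$ and $c$ is the constant term of $y$, then $p^n\ord(y-c)\in\frac16\ZZ\ord(y-c)$ for all $n\in\ZZ$. This is absurd.

Hence $y=J(Q)$, where $Q=\zeta t^s(1+\epsilon)$ with $\zeta\in\CC^\times$, $s>0$ and $\ord\epsilon>0$. The factorization of $\Phi_N$ gives $(\sigma Q)^d=Q^a$ for some positive integers $a,d$. Therefore $a=pd$, $\zeta^{a-d}=1$ and $\sigma\log(1+\epsilon)=p\log(1+\epsilon)$. The last equation forces $\epsilon=0$.
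\end{proof}

\begin{prop}\label{prop:first}
If a field $A$ foreign to $p$ contains a nontrivial step $B$ over $K$, then $B=K_J$.
\end{prop}

\begin{proof}
By Proposition~\ref{prop:linear}, $B$ is of kind (a) and $\sigma$ is unbounded on it.

We first note that $B$ has no nonconstant point $P$, on $\Gm$ or an elliptic curve $G$ over $K$, with $\sigma P$ affinely related to $P$. Indeed, in the elliptic case $j(G)\in K$ would satisfy a modular equation with $\sigma j(G)$, so it would be constant by Lemma~\ref{lem:modular}. In either case $P^*\omega$ would be a $\sigma$-eigenvector, contradicting Lemma~\ref{lem:eigen} and Proposition~\ref{prop:comm}.

In particular, $B$ has no group point. It follows that the distinct fields among the $\sigma_rB$ are independent over $K$. For a minimal dependent family would have at least three members, and Proposition~\ref{prop:group} would apply to two of them over the algebraic closure of the compositum of the rest.

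Let $\eta$ be a $\sigma$-eigenvector in $L\,dB$. The $\Gamma$-eigenvector supplied by Lemma~\ref{lem:eigen} involves finitely many of the independent lines $L\,d(\sigma_rB)$, and $\Gamma$ permutes them. After passing to a subgroup of finite index which contains $p$, we may assume that $\Gamma$ preserves $B$. For each $r\neq1$ in $\Gamma$, the field $B$ now lies in a field foreign to $r$. So $\sigma_r$ is unbounded on $B$ by Proposition~\ref{prop:linear}.

Identify $K$ with $\CC$ by an isomorphism fixing $\QQ^\alg$, and apply Theorem~\ref{thm:curves}. If $Y$ were $\Gm$ or elliptic, its generic point $P$ would be affinely related to $\sigma P$, by the argument given for group points. So $Y$ is arithmetic. Replacing it by a commensurable curve, we may take it to be a component of a Shimura curve, of genus at least two and defined over $\QQ^\alg$~\cite[Chapters 6 and 9]{Shimura}. If $Y$ is not compact, we may take it to be a modular curve $Y(N)$.

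Return to the constant field $\CC\subseteq K$. We have $K(Y)^\ur=K\cdot\CC(Y)^\ur$. By the theorem of de Franchis, every nonconstant map over $K$ from a complex curve to $Y$ is defined over $\CC$. Hence $\sigma$ preserves $\CC(Y)^\ur$. The value group of $\ord$ on this field is nonzero and stable under multiplication by $p^{\pm1}$, so it is not cyclic. Therefore $\ord$ is centered at a cusp, and $Y=Y(N)$.

Let $y\in\CC(Y)$ be the $j$-invariant. The curves with function fields $K(Y)$ and $\sigma K(Y)$ are two copies of $Y(N)$ with a common finite \'etale cover. The commensurator of $\operatorname{PSL}_2(\ZZ)$ is $\operatorname{PGL}_2^+(\QQ)$, so $y$ and $\sigma y$ satisfy a modular equation. Lemma~\ref{lem:modular} gives $B=K_J$.
\end{proof}

The next proposition removes the coefficients from a step.

\begin{prop}\label{prop:descent}
Let $k_0\subseteq k\cap B$ be closed fields, with $k$ and $B$ independent over $k_0$. Let $F/k$ be a step such that $F$ and $B$ are dependent over $k_0$.
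\begin{enumerate}
\item If $F/k$ is of kind \textup{(b)} or \textup{(c)}, then $B$ contains a nontrivial step over $k_0$ of kind \textup{(b)} or \textup{(c)}.
\item Otherwise $F\cap B$ is a nontrivial step over $k_0$ of kind \textup{(a)}.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $x$ define the step. We first find a point $y$, rational over $kB$ but not over $k$, which satisfies an equation over $k$ of the same kind.

For kind (b), some homogeneous component of the ideal of $x$ over $kB$ is not defined over $k$. Take $y$ to be its Pl\"ucker point.

For kind (c), write $\sigma x=\psi x+a$ as in Lemma~\ref{lem:constant}. By Lemma~\ref{lem:hahn}, the $L$-linear relations among the $x^*\omega$ in $\Omega_{L/kB}$ are spanned by constant relations. By the remark opening the proof of Proposition~\ref{prop:comm}, the locus of $x$ over $(kB)^\alg$ is then a coset of an abelian subvariety $G_0$, and $\psi G_0=G_0$. The image $\bar x$ of $x$ in $G/G_0$ is algebraic over $kB$. It is not $k$-rational, because $F$ and $B$ are dependent. Its conjugates over $kB$ are permuted by $Q\mapsto\psi^{-1}(\sigma Q-a)$. So their differences satisfy $\sigma^nQ=\psi^nQ$ for some $n\geq1$. By the formal logarithm and Lemma~\ref{lem:hahn}, these differences are constant. Take $y$ to be the sum of the conjugates.

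In both cases $k(y)$ is $\sigma$-stable. There is a least field $B_0$ between $k_0$ and $B$ with $k(y)\subseteq kB_0$, namely the field of definition of the kernel of $k(y)\otimes_{k_0}B\to L$. It is finitely generated over $k_0$, and it is $\sigma$-stable by minimality. Let $X$ be a smooth projective model of $B_0/k_0$. Then $\sigma$ induces a birational map from $X$ to $X^\sigma$. If the Albanese variety of $X$ is nonzero, the image of the generic point of $X$ defines a step of kind (c), and we are done.

Otherwise $y$ is of kind (b), and $\operatorname{Pic}X_k=\operatorname{Pic}X$. So $R=k\otimes_{k_0}B_0$ is a unique factorization domain with unit group $k^\times B_0^\times$. Choose homogeneous coordinates for $y$ in $R$ with no common factor. Then $\sigma y=bMy$ as vectors, with $b\in B_0^\times$ and $M$ invertible over $k$. Let $N\subseteq B_0$ be the least $k_0$-subspace such that these coordinates lie in $k\otimes N$. It is finite-dimensional, its dimension is at least two, and $\sigma N=bN$. A basis of $N$ gives a step of kind (b).

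(2) Here $F/k$ is of kind (a) and $\sigma$ is unbounded on it. Put $\Phi=(kB)^\alg$, so that $F\subseteq\Phi$. Let $\ell$ be the line spanned by $dF$ in
\[
\Omega_{\Phi/k}=\Phi\otimes_B\Omega_{B/k_0}.
\]
We claim that $\ell$ is defined over $B$.

In an algebraically closed difference field, take copies $(\Phi_j,k_j,F_j)$ of $(\Phi,k,F)$, for $j\geq1$, with the $\Phi_j$ linearly disjoint over $B$. Put $k'=(k_1k_2\cdots)^\alg$. It is independent from $B$ over $k_0$. Each $k'F_j$ has transcendence degree one over $k'$. All of them are algebraic over $k'B_0$ for one finitely generated extension $B_0\subseteq B$ of $k_0$. So, after renumbering, $F_1,\ldots,F_n$ is a minimal dependent family over $k'$, with $n\geq2$.

If $n=2$, the two copies of $\ell$ coincide. Hence $\ell$ is defined over $\Phi_1\cap\Phi_2=B$.

If $n\geq3$, apply Proposition~\ref{prop:group} to $F_1$ and $F_j$, over the algebraic closure of the compositum of $k'$ and the other $n-2$ fields. We find that $F$ has a group point $P\in G(F)$, and that its copies $P_1$ and $P_j$ are affinely related over that field. In the elliptic case, the copies of $G$ over $k_1$ and $k_2$ are isogenous, so $j(G)\in k_0$. In either case we may take $G$, and an invariant form $\omega\neq0$, over $k_0$. The forms $\eta_j=P_j^*\omega$, taken relative to $k'$, satisfy a relation
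\[
\eta_1=c_2\eta_2+\cdots+c_n\eta_n.
\]
Reduce it modulo all the forms except $\eta_1$ and $\eta_j$. The affine relation between $P_1$ and $P_j$ shows that $c_j\in k_0$. So the coordinates of $\eta_1$ lie in $\Phi_1\cap(\Phi_2\cdots\Phi_n)=B$. This proves the claim.

Consider the $k_0$-derivations of $B$ which annihilate $\ell$, and extend them to $k$-derivations of $\Phi$. Their field of constants in $\Phi$ is $\{h:dh\in\ell\}=F$, so their field of constants in $B$ is $F\cap B$. Adjoining the constants $k$ to $B$ gives a field whose constants are $k(F\cap B)$, and an algebraic extension adds only algebraic constants. Hence $F=(k(F\cap B))^\alg$. Since $k$ and $B$ are independent, the closed field $F\cap B$ has transcendence degree one over $k_0$.
\end{proof}

\begin{lem}\label{lem:subtower}
Every closed subfield $B$ of a $p$-tower is a $p$-tower.
\end{lem}

\begin{proof}
Let $K=T_0\subseteq\cdots\subseteq T_n$ be steps with $B\subseteq T_n$, and let $k_0\subsetneq B$ be a $p$-tower. The fields $(k_0T_i)^\alg$ form a chain of steps over $k_0$. Apply Proposition~\ref{prop:descent} to the first of them which is dependent with $B$ over $k_0$. We obtain a nontrivial step over $k_0$ inside $B$. Since $B$ has finite transcendence degree, we reach $B$ from $K$ after finitely many repetitions.
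\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The field $K_J$ is foreign to $p$, so the condition $J\notin T$ is necessary.

Conversely, suppose that $T$ is dependent with a field $A$ foreign to $p$. By Lemma~\ref{lem:subtower}, $T$ is a $p$-tower. Let $F/k$ be its first step for which $F$ is dependent with $A$ over $K$. Apply Proposition~\ref{prop:descent} with $k_0=K$ and $B=A$. Case (1) is excluded by Proposition~\ref{prop:linear}. So $F\cap A$ is a nontrivial step over $K$, and it equals $K_J$ by Proposition~\ref{prop:first}. Hence $J\in T$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $T_i=K\langle f_i\rangle_{p_i}$. Two fields which both contain $J$ are dependent. If at most one $T_i$ contains $J$, number the fields so that $J\notin T_i$ for $i<n$. Each $T_j$ has finite transcendence degree, so $f_j$ satisfies an algebraic $\sigma_{p_j}$-difference equation over $K$. Therefore $T_{i+1}\cdots T_n$ lies in a field foreign to $p_i$. Theorem~\ref{thm:general}, applied for each $i<n$, gives the independence of $T_1,\ldots,T_n$.

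Finally, suppose that a tower of explicit type contains $J$, and let $F/k$ be its first step with $J\in F$. If this step is of kind (b), then Proposition~\ref{prop:descent}(1) with $B=K_J$ contradicts Proposition~\ref{prop:linear}. So it is of kind (a), with $F=(kK_J)^\alg$, and $s(\sigma)=1$ or $s(\sigma^{-1})=1$. Write $p=a/b$ in lowest terms. The modular polynomials are absolutely irreducible, so
\[
[k(J,\sigma^{\pm m}J):k(J)]\geq(ab)^m\qquad\text{for all }m\geq1.
\]
This contradicts Lemma~\ref{lem:min}(3).
\end{proof}

\end{document}
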